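\documentclass[10pt,reqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Af}{\mathcal{A}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Planar flows of almost linear growth]{Global solutions of the planar Euler and Navier-Stokes equations for initial data of almost linear growth}
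\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global well-posedness of the Euler and Navier-Stokes equations in $\RR^2$ for initial velocities that have bounded vorticity and grow at a rate $h(|x|)$ with $\int_1^\infty h(r)r^{-2}\,dr<\infty$. This includes $|x|^\alpha$ for every $\alpha<1$, while the earlier theory for general bounded vorticity requires $\alpha<1/2$. The solution is unique, up to a change of frame, among all solutions with bounded vorticity and sublinear velocity. The proof rests on a local pressure expansion, an a~priori bound on dyadic scales for the distance to affine potential flows, and a stability estimate. For the Euler equations the integral condition is optimal: whenever it fails, some smooth datum bounded by $h$ has infinitely many inequivalent sublinear solutions. Global existence persists for data of growth $o(|x|\log\log|x|/\log|x|)$.
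\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec01}

This paper concerns the equations of an incompressible fluid with viscosity $\nu\geq0$,
\begin{equation}\label{NS}
\begin{split}
&\p_t u-\nu\Delta u+u\cdot\na u+\na p=0,\\
&\dv u=0,
\end{split}
\end{equation}
in the plane $\RR^2$, with the initial condition $u(\cdot,0)=u_0$. If the initial vorticity $\omega_0=\curl u_0$ belongs to $L^1\cap L^\infty$, the theory of Yudovich \cite{Y} provides a unique global solution (cf.~\cite{MB}). A bound on the vorticity alone does not prevent the velocity from growing linearly. At that rate uniqueness is lost, since $u=g(t)(x_1,-x_2)$ solves \eqref{NS} for every function~$g$. It is therefore natural to ask which sublinear rates are compatible with global well-posedness.

Bounded velocities were treated by Serfati \cite{Se} for $\nu=0$ and by Giga, Matsui, and Sawada \cite{GMS} for $\nu>0$; cf.~also \cite{TTY,Ke,Z,Ga}. For the Euler equations, growing velocities are allowed in \cite{BMP,Br} under additional integrability of the vorticity, and Elgindi and Jeong \cite{EJ} reached linear growth under $m$-fold rotational symmetry, $m\geq3$. Without such assumptions, Cozzi and Kelliher \cite{CK} obtained short-time solutions for growth below $|x|^{1/2}$ and global ones for very slow growth. The result closest to ours is due to Cobb and Koch \cite{CoKo}, who proved global existence and uniqueness for growth $|x|^\alpha$ with $\alpha<1/2$. To our knowledge, the range between $|x|^{1/2}$ and $|x|$ has remained open. Our goal is to find the exact threshold in this range.

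The exponent $1/2$ comes from the pressure. The contribution of distant fluid to $\na p$ is of size $\int |u(y)|^2|y|^{-3}\,dy$, and this integral diverges for growth $|x|^{1/2}$. Accordingly, we use a notion of solution that imposes nothing on~$p$.

\begin{Definition}[Sublinear solutions]\label{D01}
A vector field $u\in C(\RR^2\times[0,T])$ is a sublinear solution of \eqref{NS} with the initial data $u_0$ if
\begin{enumerate}
\item $u(\cdot,0)=u_0$, $\dv u=0$, and $\omega=\curl u\in L^\infty(\RR^2\times(0,T))$,
\item $\p_t\omega+\dv(u\omega)=\nu\Delta\omega$ in the sense of distributions,
\item $\sup_{0\leq t\leq T}|u(x,t)|=o(|x|)$ as $|x|\to\infty$.
\end{enumerate}
It is global if these conditions hold for every $T>0$.
\end{Definition}

Condition (2) is equivalent to the first equation in \eqref{NS} with some distribution~$p$. The class of sublinear solutions with given data is invariant under the \emph{changes of frame}
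\begin{equation}\label{frame}
u(x,t)\mapsto u(x+b(t),t)-\dot b(t),\qquad b\in C^1,\quad b(0)=\dot b(0)=0,
\end{equation}
so uniqueness can only hold up to \eqref{frame}. Let $B_r$ be the disc of radius $r$ centered at the origin. We fix a radial $\phi\in C_c^\infty(B_2;[0,1])$ with $\phi=1$ on $B_1$, and set $a[f]=\int f\phi/\int\phi$. A solution is called \emph{normalized} if $a[u(t)]=a[u_0]$ for all~$t$. Exactly one change of frame normalizes a given solution. Indeed, $b$ has to solve $\dot b=a[u(\cdot+b,t)]-a[u_0]$, and the right-hand side is continuous, locally Lipschitz in~$b$, and of at most linear growth.

To describe the initial data, we identify $\RR^2$ with $\CC$, write $z=x_1+ix_2$, and denote by
\[
\Af=\{a+s\bar z: a,s\in\CC\}
\]
the space of affine fields with zero divergence and zero curl. We refer to $s$ as the strain. For integers $k\geq0$, let
\[
f^{(k)}(x)=2^{-k}f(2^kx)
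\qquad\text{and}\qquad
\ep_k[f]=\min_{L\in\Af}\Bigl(\int|f^{(k)}-L|^2\phi\,dx\Bigr)^{1/2}.
\]
If $u$ is a sublinear solution, then so is $u^{(k)}$, with the viscosity $4^{-k}\nu$, the same time variable, and the same bound on the vorticity.

\begin{Definition}\label{D02}
We denote by $\YY$ the set of continuous divergence-free fields $f$ such that $\curl f\in L^\infty$, $f(x)=o(|x|)$ as $|x|\to\infty$, and
\[
\|f\|_{\YY}=|a[f]|+\sum_{k\geq0}\ep_k[f]<\infty .
\]
\end{Definition}

Our main result is the following.

\begin{Theorem}[Global well-posedness]\label{T01}
Let $\nu\geq0$ and $u_0\in\YY$. Then \eqref{NS} has a global sublinear solution $u$ with the initial data $u_0$, and $u(t)\in\YY$ and $\|\omega(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}$ for all $t\geq0$. Every sublinear solution with the same data, on any interval $[0,T]$, is obtained from $u$ by a change of frame.
\end{Theorem}

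By a \emph{growth rate} we mean a nondecreasing function $h\colon[0,\infty)\to(0,\infty)$ such that $h(r)/r$ is nonincreasing. If $|u_0(x)|\leq h(|x|)$, then $\ep_k[u_0]\lec 2^{-k}h(2^{k+1})$. Hence Theorem~\ref{T01} applies to every divergence-free $u_0$ with bounded vorticity and $|u_0(x)|\leq h(|x|)$, provided
\begin{equation}\label{Dini}
\int_1^\infty\frac{h(r)}{r^2}\,dr<\infty .
\end{equation}
This covers growth like $|x|^\alpha$ for $\alpha<1$ and like $|x|(\log|x|)^{-\beta}$ for $\beta>1$. Since $\YY$ is defined by averages, it also contains intermittent data with much higher peaks. For the Euler equations, \eqref{Dini} is necessary as well.

\begin{Theorem}[Non-uniqueness]\label{T02}
Let $\nu=0$, and let $h$ be a growth rate for which \eqref{Dini} fails. There exist $\kappa_0>0$ and a smooth divergence-free $u_0$, with $|u_0(x)|\leq h(|x|)$ and with vorticity tending to zero at infinity, having the following property. For every real $g\in C^1([0,1])$ with $g(0)=0$ and $|\dot g|\leq\kappa_0$, there is a normalized sublinear solution on $[0,1]$ with the initial data $u_0$ such that
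\[
\na u(0,t)=\operatorname{diag}(g(t),-g(t)).
\]
\end{Theorem}

Distinct normalized solutions are never related by \eqref{frame}. Thus \emph{the Euler equations are globally well-posed in the class of sublinear solutions, for all data with bounded vorticity and growth~$h$, if and only if \eqref{Dini} holds}. The datum in Theorem~\ref{T02} is four-fold symmetric, and the solutions with $g\not\equiv0$ break this symmetry, so there is no conflict with \cite{EJ}.

We obtain Theorem~\ref{T01} by the strategy that Bradshaw, Kukavica, and O\.za\'nski \cite{BKO} used for weak solutions in the three-dimensional half-space, following \cite{Ba,BK,BKT}. They measure the energy on regions whose size is comparable to the distance from the origin, but not smaller than a base scale $2^n$, and expand the pressure on each region. This gives a bound up to a time $T_n$, and $T_n\to\infty$ as $n\to\infty$. The bound takes the following form here.

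\begin{Theorem}[A priori bound]\label{T03}
There exist constants $c,C>0$ with the following property. Let $u$ be a normalized sublinear solution on $[0,T]$ with $u_0\in\YY$ and $|\omega|\leq M$. For $n\geq0$, set
\[
E_n=\sum_{k\geq n}\ep_k[u_0],\qquad
W_n=E_n+(ME_n)^{1/2}+2^{-n}|a[u_0]|+4^{-n}\nu,\qquad T_n=\frac{c}{W_n}.
\]
Then, for $t\leq\min\{T,T_n\}$,
\begin{equation}\label{apriori}
\sum_{k\geq n}\ep_k[u(t)]\leq8E_n
\qquad\text{and}\qquad
|u(x,t)|\leq CW_n(2^n+|x|).
\end{equation}
\end{Theorem}

The second ingredient yields both uniqueness and the convergence of approximations.

\begin{Theorem}[Stability]\label{T04}
Let $u$ and $\tilde u$ be normalized sublinear solutions on $[0,T]$, with the same viscosity and with data in $\YY$. Let $\Lambda$ be an upper bound for $T$, $\nu$, $\|u_0\|_\YY$, $\|\tilde u_0\|_\YY$, $|\curl u|$, $|\curl\tilde u|$, and $(|u|+|\tilde u|)/(1+|x|)$. Then
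\[
\sup_{R\geq1}R^{-2}\|u(t)-\tilde u(t)\|_{L^2(B_R)}\leq C\|u_0-\tilde u_0\|_{\YY}^{\exp(-Ct)},\qquad 0\leq t\leq T,
\]
where $C$ depends only on $\Lambda$.
\end{Theorem}

The main difficulty in both theorems is the pressure. To make its far field converge, we subtract from the kernel its Taylor polynomial of degree two. The equation then holds only modulo $\Af$, and we estimate the energy modulo $\Af$ as well, so that the undetermined force does no work. The strain is recovered afterwards, by summing its increments from spatial infinity inward. This is where \eqref{Dini} enters. For stability the increments need a separate estimate, which we get from test functions transported by an affine flow.

Several other ideas come from earlier work. The control of the cubic flux by the vorticity appears in \cite{Z,Ga,CoKo}, Kwon and Tsai \cite{KT} measure the energy modulo local averages, and the first step of the stability proof is the argument of \cite{Y}. Our example is built on the strain induced by distant vorticity, which was isolated in \cite{KS,E}.

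Finally, existence extends beyond the threshold for uniqueness.

\begin{Theorem}\label{T05}
Let $\nu\geq0$, and let $u_0$ be continuous and divergence-free with bounded vorticity. If $\|u_0^{(k)}\|_{L^2(B_2)}=o(k^{-1}\log k)$ as $k\to\infty$, then there is a global sublinear solution with the initial data $u_0$. In particular, this holds if $u_0(x)=o(|x|\log\log|x|/\log|x|)$.
\end{Theorem}

We do not know whether the rate in Theorem~\ref{T05} is optimal, and we prove Theorem~\ref{T02} only for $\nu=0$.

In Section~\ref{sec02} we compare the dyadic scales and derive the local pressure expansion. Theorems~\ref{T03} and~\ref{T04} are proven in Sections~\ref{sec03} and~\ref{sec04}. Section~\ref{sec05} contains the proofs of Theorems~\ref{T01} and~\ref{T05}, and Section~\ref{sec06} the construction for Theorem~\ref{T02}.

\section{Pressure formula and estimates}\label{sec02}

For $f\in L^2_{\loc}$, set
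\[
s[f]=\frac{\int fz\phi\,dx}{\int|z|^2\phi\,dx}
\qquad\text{and}\qquad
\Pi f=f-a[f]-s[f]\bar z .
\]
Since $\phi$ is radial,
\begin{equation}\label{orth}
\int\Pi f\cdot L\,\phi\,dx=0,\qquad L\in\Af,
\end{equation}
where the dot is the real scalar product. Thus $\ep_k[f]^2=\int|\Pi f^{(k)}|^2\phi$. Note that $\Pi f$ has the same divergence and curl as~$f$. We write
\[
a_k=a[f^{(k)}],\qquad s_k=s[f^{(k)}],\qquad \ep_k^*=\sum_{i\geq0}2^{-i}\ep_{k+i},
\]
and indicate the field in brackets when needed. Unless stated otherwise, implicit constants depend only on~$\phi$.

\begin{Lemma}[Comparison of scales]\label{L01}
For every $k\geq0$ and $\rho>0$,
\begin{gather}
|s_{k+1}-s_k|+|2a_{k+1}-a_k|\lec\ep_{k+1},\label{incr}\\
\|\Pi f^{(k)}\|_{L^2(B_\rho)}\lec_\rho\ep_k^*,\qquad
\int_{|y|>4}\frac{|\Pi f^{(k)}(y)|}{|y|^4}\,dy\lec\ep_k^*,\label{tails}\\
\|f^{(k)}\|_{L^2(B_2)}\lec\ep_k^*+|s_k|+2^{-k}|a_0|+\sum_{i=1}^k2^{i-k}\ep_i .\label{L2bound}
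\end{gather}
If $f(x)=o(|x|)$, then $s_k\to0$ and $|s_k|\lec\sum_{j>k}\ep_j$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L01}]
For $j\geq0$ we have
\begin{equation}\label{twoscales}
f^{(k)}(x)=2^ja_{k+j}+s_{k+j}\bar z+2^j(\Pi f^{(k+j)})(2^{-j}x).
\end{equation}
The $L^2(B_{2^j})$ norm of the last term is at most $4^j\ep_{k+j}$, because $\phi=1$ on $B_1$. Applying $a[\cdot]$ and $s[\cdot]$ with $j=1$ gives \eqref{incr}. By summation,
\[
|s_{k+j}-s_k|\lec\sum_{i=1}^j\ep_{k+i},\qquad
|a_{k+j}-2^{-j}a_k|\lec\sum_{i=1}^j2^{i-j}\ep_{k+i},
\]
and then \eqref{twoscales} implies
\[
\|\Pi f^{(k)}\|_{L^2(B_{2^j})}\lec4^j\sum_{i=0}^j\ep_{k+i}.
\]
This is the first bound in \eqref{tails}. By the Cauchy-Schwarz inequality, the annulus $B_{2^j}\setminus B_{2^{j-1}}$ contributes at most $C2^{-j}\sum_{i\leq j}\ep_{k+i}$ to the integral in \eqref{tails}, which gives the second. The remaining assertions follow from the bounds on the increments of $a_k$ and~$s_k$.
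\end{proof}

\begin{Lemma}\label{L02}
Let $f$ be continuous and divergence-free, with $|\curl f|\leq M$. Then
\begin{align}
\|f\|_{L^\infty(B_2)}&\lec\|f\|_{L^2(B_4)}+\bigl(M\|f\|_{L^2(B_4)}\bigr)^{1/2},\label{interp}\\
\|\na f\|_{L^r(B_2)}&\lec rM+\|f\|_{L^2(B_4)},\qquad 2\leq r<\infty,\label{CZ}\\
\|f^{(k)}\|_{L^\infty(B_2)}&\lec|s_k|+2^{-k}|a_0|+\ep_k^*+(M\ep_k^*)^{1/2}.\label{supbound}
\end{align}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L02}]
On a disc $D$ of radius $\rho$, write $f$ as the Biot-Savart field of $1_D\curl f$, which is bounded by $CM\rho$, plus a harmonic field. If $D$ is centered at $x\in B_2$ and $\rho\leq1$, the mean value property gives $|f(x)|\lec M\rho+\rho^{-1}\|f\|_{L^2(B_4)}$. Optimizing in $\rho$ proves \eqref{interp}. The choice $D=B_4$ and the Calder\'on-Zygmund inequality, whose constant is $O(r)$, give \eqref{CZ}.

Let $v=\Pi f^{(k)}$. Applying $a[\cdot]$ to \eqref{twoscales}, with $(0,k)$ in place of $(k,j)$, we get
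\begin{equation}\label{mean}
a_k=2^{-k}a_0-a[v(2^{-k}\cdot)].
\end{equation}
Hence $\|f^{(k)}\|_{L^\infty(B_2)}\lec|s_k|+2^{-k}|a_0|+\|v\|_{L^\infty(B_2)}$. Now use \eqref{interp} for $v$, together with \eqref{tails}.
\end{proof}

We turn to the pressure. Let $K_{ij}=-(2\pi)^{-1}\p_i\p_j\log|x|$, and let $P_{ij}(x,y)$ be the Taylor polynomial of degree two of $x\mapsto K_{ij}(x-y)$ at $x=0$. It is harmonic in $x$, and
\begin{equation}\label{kernel}
|K_{ij}(x-y)-P_{ij}(x,y)|\lec|x|^3|y|^{-5},\qquad |y|\geq2|x|.
\end{equation}
Given a continuous matrix field $F$ of at most quadratic growth, define on $B_\rho$, for $\rho\geq2$,
\begin{equation}\label{pressure}
q(x)=R_iR_j(1_{B_{2\rho}}F_{ij})(x)-\int_{4<|y|<2\rho}P_{ij}(x,y)F_{ij}(y)\,dy
+\int_{|y|>2\rho}\bigl(K_{ij}(x-y)-P_{ij}(x,y)\bigr)F_{ij}(y)\,dy,
\end{equation}
where $R_i$ are the Riesz transforms. The right-hand side does not depend on $\rho$, so $q$ is defined on $\RR^2$, and $-\Delta q=\p_i\p_jF_{ij}$. For $\rho=2$ only the near field and the far field remain, and we obtain
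\begin{equation}\label{qest}
\|q\|_{L^2(B_2)}\lec\|F\|_{L^2(B_4)}+\int_{|y|>4}\frac{|F(y)|}{|y|^5}\,dy .
\end{equation}
For general $\rho$, we use \eqref{kernel} and $|P_{ij}(x,y)|\lec\sum_{l=0}^2|x|^l|y|^{-2-l}$ to get
\begin{equation}\label{qgrowth}
\|q\|_{L^2(B_\rho)}\lec\rho^3\log\rho\;\sup_y\frac{|F(y)|}{(1+|y|)^2}.
\end{equation}

\begin{Lemma}[Local pressure expansion]\label{L03}
Let $f$ and $F$ be continuous on $\RR^2\times[0,T]$, with $|f|\leq N(1+|x|)$, $|F|\leq N(1+|x|)^2$, $\dv f=0$, and $|\curl f|\leq N$. Assume that
\[
\curl(\p_tf-\nu\Delta f+\dv F)=0 .
\]
Then $v=\Pi f$ and the function $q$ in \eqref{pressure} satisfy
\begin{equation}\label{veq}
\p_tv-\nu\Delta v+\dv F+\na q=\ell,\qquad \ell\in L^\infty(0,T;\Af).
\end{equation}
Moreover, $\p_tv$ is bounded in $L^\infty(0,T;H^{-1}(B_2))$ in terms of $N$ and $\nu$. The function $t\mapsto\int|v|^2\phi$ is Lipschitz, and
\begin{equation}\label{LEI}
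\frac{d}{dt}\int|v|^2\phi\leq\nu\int|v|^2\Delta\phi+2\int F:\na(\phi v)+2\int q\,v\cdot\na\phi .
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L03}]
Denote the left-hand side of \eqref{veq} by $\ell$. For $\vartheta\in C_c^\infty(0,T)$, the distribution $G=\int\ell\vartheta\,dt$ has zero curl and zero divergence, so it is a harmonic field. For $|x|\leq\rho$, the mean value property gives $G(x)=a[G(x+\rho\,\cdot)]$. Moving all derivatives in $\ell$ onto the test functions and using \eqref{qgrowth}, we find $|G(x)|\leq C\rho\log\rho$ for $\rho\geq2$. By the Liouville theorem $G$ is affine, and thus $G\in\Af$.

Therefore $\ell$ is an $\Af$-valued distribution in time. It is determined by its pairings with $\phi L$, where $L\in\Af$. In these pairings the term $\p_tv$ drops out by \eqref{orth}, and the other terms are bounded functions of $t$. This proves \eqref{veq} and the bound on $\p_tv$. Since $v\in L^\infty(0,T;H^1(B_2))$ by \eqref{CZ}, we may test \eqref{veq} with $\phi v$. The field $\ell$ does not contribute, again by \eqref{orth}. Dropping the dissipation, we arrive at \eqref{LEI}.
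\end{proof}

The last lemma of this section describes the strain in terms of the vorticity. We write $\na^\perp=(-\p_2,\p_1)$, and for $\psi\in C_c^\infty(\RR^2)$ we introduce the symmetric bilinear form
\[
Q_\psi(f,g)=-\frac12\int(f_ig_j+g_if_j)\,\p_i(\na^\perp\psi)_j\,dx .
\]
Complex-valued test functions are split into real and imaginary parts.

\begin{Lemma}\label{L04}
There exists $\Psi\in C_c^\infty(B_4;\CC)$ such that every divergence-free $f\in H^1_{\loc}$ satisfies
\begin{equation}\label{strain}
s_k-s_{k+1}=\int\Psi\curl f^{(k)}\,dx,\qquad k\geq0 .
\end{equation}
Also, for all such $f$, all $\psi\in C_c^\infty$, and all $L\in\Af$,
\begin{equation}\label{Qid}
\int(\curl f)\,f\cdot\na\psi\,dx=Q_\psi(f,f)=Q_\psi(f+L,f-L).
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L04}]
By a change of variables, $s_k-s_{k+1}=\int f^{(k)}z\,\varrho(|z|^2)\,dx$, where
\[
\varrho(|z|^2)=\frac{\phi(z)-\phi(z/2)/16}{\int|z|^2\phi}.
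\]
The function $\varrho$ is constant near zero, and $\int_0^\infty\tau\varrho(\tau)\,d\tau=0$. Hence
\[
H(z)=\bar z^{-2}\int_0^{|z|^2}\tau\varrho(\tau)\,d\tau
\]
belongs to $C_c^\infty(B_4)$, and $\p_zH=z\varrho(|z|^2)$. Since $\p_zf^{(k)}=\frac i2\curl f^{(k)}$, integration by parts gives \eqref{strain} with $\Psi=-iH/2$.

The first equality in \eqref{Qid} follows by testing $f\cdot\na f=\na|f|^2/2+(\curl f)f^\perp$ with $\na^\perp\psi$. It shows that $Q_\psi(L,L)=0$, which implies the second.
\end{proof}

\section{A priori bound}\label{sec03}

For a sublinear solution $u$ on $[0,T]$, set
\[
U_n(t)=\sup_x\frac{|u(x,t)|}{2^n+|x|}
\qquad\text{and}\qquad
\eta_k=\sup_{j\geq k}2^{(k-j)/2}\ep_j[u_0].
\]
Directly from the definitions,
\begin{equation}\label{envelope}
U_n\lec\sup_{k\geq n}\|u^{(k)}\|_{L^\infty(B_2)},\qquad
\eta_{k+i}\leq2^{i/2}\eta_k,\qquad
\sum_{k\geq n}\eta_k\leq4\sum_{k\geq n}\ep_k[u_0].
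\end{equation}
The next statement does not require $u_0\in\YY$.

\begin{Lemma}\label{L05}
There exists $C_1>0$ such that, for all $k\geq n\geq0$ and $t\in[0,T]$,
\begin{equation}\label{gronwall}
\ep_k[u(t)]\leq\eta_k\exp\Bigl(C_1\int_0^t(U_n(\tau)+4^{-n}\nu)\,d\tau\Bigr).
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L05}]
Fix $k\geq n$, and let $f=u^{(k)}$, $v=\Pi f$, and $L=f-v\in\Af$. Then
\[
|f|+|L|\lec U_n(1+|x|)\qquad\text{and}\qquad|\na L|\lec U_n .
\]
Since $\dv(L\otimes L)=\na|L|^2/2$ is a gradient, Lemma~\ref{L03} applies with the viscosity $4^{-k}\nu$ and
\[
F=f\otimes f-L\otimes L=f\otimes v+v\otimes L .
\]
We have $|F|\lec U_n(1+|x|)|v|$, and so $\|q\|_{L^2(B_2)}\lec U_n\ep_k^*$ by \eqref{qest} and \eqref{tails}. Also,
\[
\int F:\na(\phi v)=\frac12\int|v|^2f\cdot\na\phi-\int\phi\,v\cdot(v\cdot\na L)\lec U_n(\ep_k^*)^2 .
\]
Thus \eqref{LEI} becomes
\[
\frac{d}{dt}\ep_k^2\lec(U_n+4^{-n}\nu)(\ep_k^*)^2 .
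\]
For $\delta>0$, let
\[
\alpha_n(t)=\sup_{k\geq n}\frac{\ep_k[u(t)]^2}{(\eta_k+\delta)^2}.
\]
This function is bounded, because $\ep_k\lec U_n$, and $\alpha_n(0)\leq1$. The second inequality in \eqref{envelope} gives $(\ep_k^*)^2\lec(\eta_k+\delta)^2\alpha_n$, whence
\[
\alpha_n(t)\leq1+C\int_0^t(U_n+4^{-n}\nu)\,\alpha_n\,d\tau .
\]
We apply the Gronwall inequality and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T03}]
Let $t_*$ be the largest time in $[0,T]$ such that
\begin{equation}\label{tstar}
C_1\int_0^{t_*}(U_n+4^{-n}\nu)\,d\tau\leq\log2 .
\end{equation}
On $[0,t_*]$, Lemma~\ref{L05} and \eqref{envelope} give $\sum_{k\geq n}\ep_k[u(t)]\leq8E_n$. As $u(t)$ is sublinear, Lemma~\ref{L01} then shows that $|s_k|+\ep_k^*\lec E_n$ for $k\geq n$. The normalization fixes $a_0=a[u_0]$, so \eqref{supbound} and \eqref{envelope} yield
\[
U_n(t)+4^{-n}\nu\leq CW_n,\qquad t\leq t_* .
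\]
If $t_*<T$, then \eqref{tstar} is an equality, which forces $t_*\geq(\log2)/(CC_1W_n)$.
\end{proof}

\section{Stability}\label{sec04}

In this section, constants may depend on $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{T04}]
Let $w=u-\tilde u$ and
\[
X(t)=\sup_{k\geq0}\|w^{(k)}(t)\|_{L^2(B_2)} .
\]
This is comparable to the quantity in the statement. It satisfies $X\lec1$ and $\|w^{(k)}\|_{L^2(B_\rho)}\lec\rho^2X$ for $\rho\geq1$. Fix $N\geq1$, depending only on $\Lambda$, with $X^2\leq e^{-2}N$. By the normalization, $|a_0[w(t)]|\leq\|w_0\|_\YY$, so \eqref{L2bound} gives
\begin{equation}\label{Xsplit}
X(t)\lec\|w_0\|_\YY+\sup_k\ep_k[w(t)]+\sup_k|s_k[w(t)]| .
\end{equation}
Moreover, Lemma~\ref{L05} with $n=0$ and \eqref{envelope} show that
\begin{equation}\label{summable}
\sum_{k\geq0}\sup_{t\leq T}\bigl(\ep_k^*[u(t)]+\ep_k^*[\tilde u(t)]\bigr)\lec1 .
\end{equation}
We estimate the two suprema in \eqref{Xsplit} separately. In both steps we fix $k$ and write $f=u^{(k)}$ and $\tilde f=\tilde u^{(k)}$, so that $|f|+|\tilde f|\lec1+|x|$.

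\medskip
\noindent\emph{Step~1.} We show that
\begin{equation}\label{step1}
\sup_k\ep_k[w(t)]^2\lec\|w_0\|_\YY^2+\int_0^tX^2\log(N/X^2)\,d\tau .
\end{equation}

Apply Lemma~\ref{L03} to $w^{(k)}$ with $F=f\otimes f-\tilde f\otimes\tilde f$. Since $|F|\lec(1+|x|)|w^{(k)}|$, the estimate \eqref{qest} gives $\|q\|_{L^2(B_2)}\lec X$. Write $w^{(k)}=v+L$ with $v=\Pi w^{(k)}$. Then $\|v\|_{L^2(B_2)}+|\na L|\lec X$ and $\|v\|_{L^\infty(B_2)}\lec1$. We have
\[
\int F:\na(\phi v)=\frac12\int|v|^2f\cdot\na\phi-\int\phi\,v\cdot(f\cdot\na L)-\int\phi\,v\cdot(w^{(k)}\cdot\na\tilde f).
\]
The first two terms are $O(X^2)$. By \eqref{CZ} and interpolation between $L^1$ and $L^\infty$, the third is bounded by
\[
\|\na\tilde f\|_{L^r(B_2)}\bigl\||v||w^{(k)}|\bigr\|_{L^{r/(r-1)}(B_2)}\lec rX^{2-2/r},\qquad r\geq2 .
\]
We choose $r=\log(N/X^2)$, for which $X^{-2/r}\leq e$, and integrate \eqref{LEI} in time.

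\medskip
\noindent\emph{Step~2.} We show that
\begin{equation}\label{step2}
\sup_k|s_k[w(t)]|\lec\|w_0\|_\YY+\int_0^tX\,d\tau .
\end{equation}

Summing \eqref{incr} would not give a bound linear in $X$, so we use \eqref{strain} instead. Fix $t$, let $\tilde v=\Pi\tilde f$ and $\tilde L=\tilde f-\tilde v$, and let $\psi$ solve
\[
\p_\tau\psi+\tilde L\cdot\na\psi=0\quad\text{for }0\leq\tau\leq t,\qquad\psi(t)=\Psi .
\]
The coefficients of $\tilde L$ are continuous in time and bounded uniformly in $k$. Thus $\psi(\tau)$ is the composition of $\Psi$ with an affine map. It is bounded in $C^3$ and supported in a disc $B_\rho$, with bounds that depend only on $\Lambda$.

We test the vorticity equations for $f$ and $\tilde f$ with $\psi$ and subtract. Since $\tilde L$ is curl-free, \eqref{strain} and \eqref{Qid} give
\begin{equation}\label{moment}
\begin{split}
(s_k-s_{k+1})[w(t)]&=\int\psi(0)\curl w_0^{(k)}\,dx+4^{-k}\nu\int_0^t\!\int\Delta\psi\,\curl w^{(k)}\,dx\,d\tau\\
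&\quad+\int_0^t\Bigl(Q_\psi(\tilde v+w^{(k)},\tilde v+w^{(k)})-Q_\psi(\tilde v,\tilde v)\Bigr)d\tau .
\end{split}
\end{equation}
In the first term we replace $w_0^{(k)}$ by $\Pi w_0^{(k)}$ and integrate by parts. By \eqref{tails}, this term is $O(\ep_k^*[w_0])$. The second term is $O(4^{-k}\int_0^tX)$. With $v$ and $L$ as in Step~1, the last integrand equals
\[
2Q_\psi(\tilde v,w^{(k)})+Q_\psi(w^{(k)}+L,v),
\]
by \eqref{Qid}. Now \eqref{tails} gives $\|\tilde v\|_{L^2(B_\rho)}+\|v\|_{L^2(B_\rho)}\lec\ep_k^*[u]+\ep_k^*[\tilde u]$, while $w^{(k)}$ and $L$ are $O(X)$ in $L^2(B_\rho)$. Therefore
\[
\bigl|(s_k-s_{k+1})[w(t)]\bigr|\lec\ep_k^*[w_0]+\int_0^t\bigl(\ep_k^*[u]+\ep_k^*[\tilde u]+4^{-k}\bigr)X\,d\tau .
\]
As $s_k[w(t)]\to0$ for $k\to\infty$, we obtain \eqref{step2} by summing in $k$ and using \eqref{summable}.

\medskip
Combining \eqref{Xsplit}, \eqref{step1}, and \eqref{step2}, we get
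\[
X(t)^2\leq C\|w_0\|_\YY^2+C\int_0^tX^2\log(N/X^2)\,d\tau .
\]
The function $y\log(N/y)$ is increasing on $(0,N/e)$, and the Osgood lemma yields $X(t)\leq C\|w_0\|_\YY^{\exp(-Ct)}$.
\end{proof}

\section{Existence}\label{sec05}

We use the classical fact that, for $\nu\geq0$ and divergence-free data in $C_c^\infty(\RR^2)$, the system \eqref{NS} has a global smooth solution, which is bounded on every $\RR^2\times[0,T]$ and satisfies $\|\omega(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}$; see \cite[Chapter~3]{MB}.

Both existence proofs start from the same approximation. Let $u_0$ be continuous and divergence-free, with bounded vorticity and $u_0(x)=o(|x|)$. Set $e_k=\|u_0^{(k)}\|_{L^2(B_2)}$, so that $e_k\to0$. Write $u_0=\na^\perp\psi_m$, where $\psi_m$ has zero mean on $B_{2^{m+1}}$, and define
\[
f_m=\na^\perp\bigl(\phi(2^{-m}\cdot)\psi_m\bigr).
\]
By the Poincar\'e inequality, $\|f_m\|_{L^2}\lec4^me_m$. Hence
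\begin{equation}\label{approx}
f_m^{(k)}=u_0^{(k)}\ \text{ on }B_2\quad(k<m),\qquad
\|f_m^{(k)}\|_{L^2(B_2)}\lec4^{m-k}e_m\quad(k\geq m).
\end{equation}
Also,
\[
\|\curl f_m\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}+C2^{-m}\|u_0\|_{L^\infty(B_{2^{m+1}})}=\|\omega_0\|_{L^\infty}+o(1).
\]
Let $u_0^m\in C_c^\infty$ be a mollification of $f_m$ with $\|u_0^m-f_m\|_{L^2}\leq2^{-m}$, and let $u^m$ be the classical solution with this data, normalized by a change of frame. Each $u^m$ is a sublinear solution which is bounded on finite time intervals, and $|\curl u^m|\leq\|\omega_0\|_{L^\infty}+o(1)$.

\begin{proof}[Proof of Theorem~\ref{T01}]
For uniqueness, we normalize two solutions with the same data and apply Theorem~\ref{T04}.

For existence, \eqref{approx} gives
\[
\|u_0^m-u_0\|_\YY\lec2^{-m}+e_m+\sum_{k\geq m}\ep_k[u_0]\to0 .
\]
Let $W_n$ and $T_n$ be as in Theorem~\ref{T03}, for $u_0$ and $M=\|\omega_0\|_{L^\infty}+1$. The corresponding quantities for $u_0^m$ converge to them as $m\to\infty$. Fix $T>0$. Since $W_n\to0$, we have $T_n>T$ for all large $n$. For each such $n$, the bounds \eqref{apriori} hold for $u^m$ on $[0,T]$ once $m$ is large.

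In particular, $|u^m|\leq C(1+|x|)$ on $[0,T]$, uniformly in $m$. By Theorem~\ref{T04}, $(u^m)$ is a Cauchy sequence in $C([0,T];L^2_{\loc})$, and by \eqref{interp} it converges locally uniformly to some $u$. The vorticities converge weakly-$*$, so $u$ satisfies (1) and (2) of Definition~\ref{D01}, as well as $\|\omega(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}$. The limit inherits \eqref{apriori} for every large $n$. Since $W_n\to0$, this gives (3) and $u(t)\in\YY$. As $T$ was arbitrary, the solution is global.
\end{proof}

\begin{Remark}\label{R01}
{\rm
Power rates are preserved in the averaged sense. Suppose that $\|u_0\|_{L^2(B_R)}\lec R^{1+\alpha}$ for $R\geq1$, where $0<\alpha<1$. Then $\eta_k\lec2^{(\alpha-1)k}$. By Lemmas~\ref{L05} and~\ref{L01}, the normalized solution satisfies $\|u(t)\|_{L^2(B_R)}\leq CR^{1+\alpha}$ for $R\geq1$ and $t\leq T$, with $C$ depending on $u_0$, $\nu$, $\alpha$, and~$T$.
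}
\end{Remark}

Without \eqref{Dini}, the strain can no longer be bounded by $\sum_{j>k}\ep_j$. We use its evolution equation instead, and allow its rate of decay in $k$ to deteriorate with time.

\begin{proof}[Proof of Theorem~\ref{T05}]
By \eqref{interp} we have $u_0(x)=o(|x|)$, so the solutions $u^m$ are defined. Fix $T>0$, and let $\lambda\in(0,1]$ be such that $\lambda T$ is smaller than a constant determined below. By the hypothesis and \eqref{approx}, for $n\geq3$ large and all large $m$,
\[
\|(u_0^m)^{(k)}\|_{L^2(B_2)}\lec\lambda k^{-1}\log k,\qquad k\geq n .
\]
Consider $u^m$, and define $t_*$ by \eqref{tstar}. On $[0,t_*]$, Lemma~\ref{L05} gives $\ep_k^*\lec\lambda k^{-1}\log k$ for $k\geq n$. Write $f=(u^m)^{(k)}=v+L$ with $v=\Pi f$. If $n$ is large in terms of $\|\omega_0\|_{L^\infty}$, $a[u_0]$, and $\nu$, then \eqref{supbound} and \eqref{tails} imply
\begin{equation}\label{ks}
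\|f\|_{L^\infty(B_2)}+\|f+L\|_{L^2(B_4)}+4^{-k}\nu\lec|s_k|+k^{-1/3},\qquad k\geq n .
\end{equation}
Testing the vorticity equation with $\Psi$ and using Lemma~\ref{L04}, we obtain
\[
\Bigl|\frac{d}{dt}(s_k-s_{k+1})\Bigr|
\leq|Q_\Psi(f+L,v)|+4^{-k}\nu\Bigl|\int\Delta\Psi\curl v\Bigr|
\lec\lambda\frac{\log k}{k}\bigl(|s_k|+k^{-1/3}\bigr).
\]
Set
\[
d(t)=\frac13-\frac{t}{6T}
\qquad\text{and}\qquad
Z=\sup_{k\geq n,\ t\leq t_*}k^{d(t)}|s_k(t)| .
\]
Since $u^m$ is bounded, $s_k\to0$ exponentially, and $Z$ is finite. Summing over the scales $j\geq k$ gives
\begin{align*}
|s_k(t)|&\lec k^{-1/3}+\lambda(1+Z)\int_0^t\sum_{j\geq k}j^{-1-d(\tau)}\log j\,d\tau\\
&\lec k^{-1/3}+\lambda(1+Z)\int_0^tk^{-d(\tau)}\log k\,d\tau
\lec\bigl(1+\lambda T(1+Z)\bigr)k^{-d(t)} .
\end{align*}
Thus $Z\lec1$ if $\lambda T$ is small enough. By \eqref{ks} and \eqref{envelope},
\begin{equation}\label{sixth}
|s_k|+U_k+4^{-k}\nu\lec k^{-1/6},\qquad k\geq n,\quad t\leq t_* .
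\end{equation}
Increasing $n$ if necessary, we see from \eqref{tstar} that $t_*=T$.

It remains to pass to the limit. For fixed $k$, the fields $v^m=\Pi(u^m)^{(k)}$ are bounded in $L^\infty(0,T;W^{1,4}(B_2))$ by \eqref{CZ}, and their time derivatives are bounded in $L^\infty(0,T;H^{-1}(B_2))$ by Lemma~\ref{L03}. They are therefore precompact in $C(\overline{B_2}\times[0,T])$. By \eqref{twoscales} and \eqref{mean},
\[
u^m(x,t)=a[u_0^m]+2^k\bigl(v^m(2^{-k}x,t)-a[v^m(2^{-k}\cdot,t)]\bigr)+s_k\bar z .
\]
On a fixed disc, the last term is uniformly small for large $k$, by \eqref{sixth}. Hence $(u^m)$ is precompact in the topology of locally uniform convergence. A diagonal subsequence converges for all $T$, and its limit is a global sublinear solution by \eqref{sixth}.
\end{proof}

\section{Non-uniqueness}\label{sec06}

We place a ring of vorticity of strength $\gamma_j$ at the radius $r_j=16^j$ and prescribe the strain $g(t)$ at the origin. Each ring is deformed by the strain $\sigma_j$ that it feels, and this changes the strain $\sigma_{j+1}$ felt by the next ring. The rings are chosen so that, to leading order, $\dot\sigma_{j+1}=\dot\sigma_j-\gamma_j\sigma_j$. When $\sum\gamma_j=\infty$, this recursion screens the prescribed strain completely, and no trace of it remains at infinity.

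\begin{proof}[Proof of Theorem~\ref{T02}]
Fix $\beta\in C_c^\infty((1,2))$ with $\int\beta(r)r^{-1}\,dr=1$. Constants below depend only on $\beta$. We first choose a small $\kappa>0$ and then $\delta>0$, small in terms of $\kappa$, and we put $\kappa_0=\kappa/4$. For $j\geq1$, let
\[
\gamma_j=\delta\min\Bigl\{\frac{h(r_j)}{r_j},\frac1j\Bigr\},\qquad
\omega_{0,j}(re^{i\theta})=-\gamma_j\,\beta(r/r_j)\sin4\theta .
\]
Then $\gamma_j$ is nonincreasing and $r_j\gamma_j$ is nondecreasing. The failure of \eqref{Dini} gives $\sum h(r_j)/r_j=\infty$, and so, by the Cauchy condensation test,
\begin{equation}\label{gammas}
\sum_j\gamma_j=\infty,\qquad\text{while}\qquad\sum_j\gamma_j^2\leq2\delta^2 .
\end{equation}
Set $A_j=\{r_j/2\leq|z|\leq4r_j\}$. The sets $\Sigma_1=\{|z|\leq4r_1\}$ and $\Sigma_j=\{r_j/4\leq|z|\leq4r_j\}$, $j\geq2$, cover the plane, and $A_j\subset\Sigma_j$. Fix $g$ as in the statement.

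\medskip
\noindent\emph{Step~1.} We associate a velocity with a sequence of rings.

Let $\KK$ be the set of sequences $(\omega_j)_{j\geq1}$ of real functions on $\RR^2\times[0,1]$ such that $\omega_j(0)=\omega_{0,j}$,
\[
|\omega_j(t)|\leq\|\beta\|_{L^\infty}\gamma_j1_{A_j},\qquad
\omega_j(-z,t)=\omega_j(z,t)=-\omega_j(\bar z,t),
\]
and
\begin{equation}\label{timelip}
\Bigl|\int(\omega_j(t)-\omega_j(t'))\psi\Bigr|\leq4r_j\|\omega_{0,j}\|_{L^1}\|\na\psi\|_{L^\infty}|t-t'|,\qquad\psi\in C_c^\infty .
\end{equation}
We give $\KK$ the topology of uniform convergence in $t$ of each $\int\omega_j\psi$. It is nonempty, convex, metrizable, and compact by the Arzel\`a-Ascoli theorem. For an element of $\KK$, define $u$ by
\begin{equation}\label{udef}
\overline{u(z,t)}=g(t)z+\frac1{2\pi i}\sum_j\int\frac{z^3\,\omega_j(\zeta,t)}{\zeta^2(z^2-\zeta^2)}\,dA(\zeta),
\end{equation}
where $dA$ is the area measure. Since $\omega_j$ is even and
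\[
\frac{z^3}{\zeta^2(z^2-\zeta^2)}=\frac12\Bigl(\frac1{z-\zeta}+\frac1{z+\zeta}\Bigr)+\frac z{\zeta^2},
\]
the $j$-th term in \eqref{udef} equals $\overline{u_j}+D_jz$. Here $u_j$ is the Biot-Savart field of $\omega_j$, and
\[
D_j(t)=\frac1{2\pi i}\int\frac{\omega_j(\zeta,t)}{\zeta^2}\,dA(\zeta).
\]
By the reflection symmetry $D_j$ is real. Also, $|D_j|\lec\gamma_j$ and $D_j(0)=0$. We set $\sigma_j=g+\sum_{i<j}D_i$ and claim that
\begin{equation}\label{local}
|u(z,t)-\sigma_j(t)\bar z|\leq C\gamma_j|z|,\qquad z\in\Sigma_j .
\end{equation}
For $i<j$ we have $|u_i(z)|\lec\gamma_ir_i^2/|z|\leq\gamma_jr_jr_i/|z|$, and these terms sum to $O(\gamma_j|z|)$. If $|z|\leq r_i/4$, the $i$-th term of \eqref{udef} is $O(\gamma_i|z|^3r_i^{-2})$. This handles all $i>j$, and also $i=j$ when $|z|\leq r_j/4$. For $i=j$ and $|z|\geq r_j/4$, we use $|u_j|\lec\gamma_jr_j$ and $|D_j|\lec\gamma_j$. This proves \eqref{local}.

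The same bounds show that the series converges locally uniformly, with holomorphic tails. Hence $u$ is continuous and divergence-free, $\curl u=\sum_j\omega_j$, and $u$ is locally log-Lipschitz in $z$, uniformly in $t$. Moreover,
\[
|u|\lec|z|\log(e+|z|),\qquad u(-z)=-u(z),\qquad u(\bar z)=\overline{u(z)} .
\]
As $z$ ranges over a compact set, the kernels in \eqref{udef} form a compact subset of $L^1(A_j)$. Therefore convergence in $\KK$ implies locally uniform convergence of $u$, as well as uniform convergence of each $\sigma_j$.

\medskip
\noindent\emph{Step~2.} We solve a truncated problem.

Let $\chi\colon\RR\to[0,1]$ be continuous, equal to $1$ on $[-\kappa,\kappa]$, and equal to $0$ outside $[-2\kappa,2\kappa]$. Let $\Phi_j(t)$ be the flow of $\chi(\sigma_j(t))u$. By Step~1, it is a uniquely defined family of area-preserving homeomorphisms that commute with $z\mapsto-z$ and $z\mapsto\bar z$. If $\delta$ is small, \eqref{local} gives
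\begin{equation}\label{speed}
|\chi(\sigma_j)u|\leq3\kappa|z|\qquad\text{on }A_j .
\end{equation}
For $3\kappa<\log2$, trajectories starting in $\{r_j\leq|z|\leq2r_j\}$ thus stay in $A_j$ up to time $1$, with speed at most $4r_j$. It follows that
\[
(\omega_j)_j\mapsto\bigl(\omega_{0,j}\circ\Phi_j(t)^{-1}\bigr)_j
\]
maps $\KK$ into itself. The map is continuous, since locally uniform convergence of the fields and uniqueness of trajectories imply locally uniform convergence of the flows. The Schauder-Tychonoff theorem provides a fixed point, which we consider from now on. Then
\begin{equation}\label{Dlag}
D_j(t)=\frac1{2\pi i}\int\omega_{0,j}\,\Phi_j(t)^{-2}\,dA,
\end{equation}
where, here and below, powers of $\Phi_j$ are powers of the complex number $\Phi_j(t)(\zeta)$. In particular, $\sigma_j\in C^1([0,1])$ and $\sigma_j(0)=0$.

\medskip
\noindent\emph{Step~3.} We show that the truncation is inactive.

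Let
\[
\EE_j=\int_0^1e^{-t}\dot\sigma_j^2\,dt .
\]
We prove by induction that $\EE_j\leq\kappa^2/4$. For $j=1$ we have $\EE_1\leq\kappa^2/16$. If the bound holds for $j$, then $\|\sigma_j\|_{L^\infty}\leq(e\EE_j)^{1/2}\leq\kappa$, so $\Phi_j$ is the flow of $u$ itself. Differentiating \eqref{Dlag} and using \eqref{local}, we get
\begin{equation}\label{Ddot}
\dot D_j=-\gamma_j\mu_j\sigma_j+O(\gamma_j^2),\qquad\text{where}\quad
\mu_j(t)=\frac1{\pi i\gamma_j}\int\omega_{0,j}\,\Phi_j^{-3}\,\overline{\Phi_j}\,dA .
\end{equation}
By symmetry $\mu_j$ is real. Since $\int_0^{2\pi}e^{-4i\theta}\sin4\theta\,d\theta=-i\pi$, we have $\mu_j(0)=1$. By \eqref{speed}, $|\dot\mu_j|\leq C\kappa\leq1/4$ if $\kappa$ is small. Thus $\mu_j\geq3/4$ and $\mu_j-\dot\mu_j\geq1/2$ on $[0,1]$. Integration by parts now gives
\[
2\int_0^1e^{-t}\mu_j\sigma_j\dot\sigma_j\,dt
=e^{-1}\mu_j(1)\sigma_j(1)^2+\int_0^1e^{-t}(\mu_j-\dot\mu_j)\sigma_j^2\,dt
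\geq\frac1{2e}\|\sigma_j\|_{L^2(0,1)}^2 .
\]
We expand the square of $\dot\sigma_{j+1}=\dot\sigma_j+\dot D_j$, and use \eqref{Ddot}, $|\dot D_j|\lec\gamma_j$, and $\EE_j\leq1$. This yields
\begin{equation}\label{energy}
\EE_{j+1}\leq\EE_j-\frac{\gamma_j}{2e}\|\sigma_j\|_{L^2(0,1)}^2+C\gamma_j^2 .
\end{equation}
By the induction hypothesis, \eqref{energy} also holds for all smaller indices. Summing and recalling \eqref{gammas}, we obtain $\EE_{j+1}\leq\kappa^2/16+2C\delta^2\leq\kappa^2/4$ for small $\delta$, which closes the induction.

Consequently every $\omega_j$ is transported by $u$. The sum $\curl u=\sum_j\omega_j$ is locally finite and bounded, so $u$ satisfies (1) and (2) of Definition~\ref{D01} with $\nu=0$ and $u_0=u(\cdot,0)$.

\medskip
\noindent\emph{Step~4.} We show that $u$ is sublinear.

Set $y_j=\|\sigma_j\|_{L^2(0,1)}$. By \eqref{energy}, $\sum_j\gamma_jy_j^2<\infty$. Since $|y_{j+1}-y_j|\lec\gamma_j$, we have
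\[
\sum_j|y_{j+1}^3-y_j^3|\lec\sum_j\gamma_j(y_j^2+\gamma_j^2)<\infty .
\]
Thus $y_j$ converges, and the limit is zero because $\sum_j\gamma_j=\infty$. It follows that
\[
\|\sigma_j\|_{L^\infty(0,1)}^2\leq2y_j\|\dot\sigma_j\|_{L^2(0,1)}\to0,
\]
and \eqref{local} gives condition (3) of Definition~\ref{D01}.

Finally, $u_0$ does not depend on $g$, since $g(0)=0$. It is smooth, because its vorticity $\sum_j\omega_{0,j}$ is smooth, and this vorticity tends to zero at infinity. As $\sigma_j(0)=0$, the bound \eqref{local} and the monotonicity properties of $h$ give, on $\Sigma_j$,
\[
|u_0(z)|\leq C\delta\,\frac{h(r_j)}{r_j}\,|z|\leq4C\delta\,h(|z|)\leq h(|z|)
\]
for small $\delta$. The solution is odd in $z$, and hence normalized. Near the origin, \eqref{udef} shows that $u=g(t)\bar z+O(|z|^3)$, which is the required formula for $\na u(0,t)$.
\end{proof}

\end{document}
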